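\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\restr}{\upharpoonright}
\newcommand{\sub}{\subseteq}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Hom}{\textsf{Hom}}
\newcommand{\Code}{\textsf{Code}}
\newcommand{\ZFC}{\textsc{ZFC}}
\newcommand{\CH}{\textsc{CH}}
\newcommand{\MA}{\textsc{MA}}
\newcommand{\MM}{\textsc{MM}}
\newcommand{\PFA}{\textsc{PFA}}
\newcommand{\BPFA}{\textsc{BPFA}}
\newcommand{\NS}{\mathrm{NS}}

\title[$\Pi_2$--maximality fails with large continuum]{$\Pi_2$--maximality fails with large continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

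\begin{document}

\begin{abstract}
We find two $\Pi_2$ sentences over $(H(\omega_2),\in,\omega_1)$, both consequences of the Bounded Proper Forcing Axiom, such that each is consistent with an arbitrarily large continuum while their conjunction implies $2^{\aleph_0}\leq\aleph_2$. One of the two consistency proofs uses large cardinals. Hence there is no largest $\Pi_2$ fragment of $\PFA$ compatible with $2^{\aleph_0}>\aleph_2$, and Woodin's $\Pi_2$--maximality theorem has no analogue for large continuum. This is the counterpart above $\aleph_2$ of the theorem of Asper\'o, Larson and Moore for $\CH$.
\end{abstract}

\maketitle

\section{Introduction}

How much of the Proper Forcing Axiom ($\PFA$) can be kept when the continuum is larger than $\aleph_2$? Asper\'o and Mota introduced iterations with symmetric side conditions to study this question, and showed that several fragments of $\PFA$ put no bound on the continuum (\cite{AM1}, \cite{AM2}). In \cite{AM3} they tried to extend the method to Moore's principle Measuring.\footnote{The journal version of \cite{AM3} was retracted in 2022. Nothing below depends on it.} Asper\'o and Golshani \cite{AG} later announced a single model with large continuum for a wide class of consequences of $\PFA$. The best possible outcome of this line of work would be one model containing every consequence of $\PFA$, at the level of $H(\omega_2)$, that is individually compatible with large continuum. We prove that there is no such model.

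By a \emph{$\Pi_2$ sentence} we mean a $\Pi_2$ sentence evaluated in $(H(\omega_2),\in,\omega_1)$. Measuring, $\MA_{\aleph_1}$ and the failure of Club Guessing all have this form. Woodin \cite{Woodin} proved from large cardinals that all forceable $\Pi_2$ sentences hold together in one model, where $2^{\aleph_0}=\aleph_2$. He asked whether a similar maximality holds relative to $\CH$. Asper\'o, Larson and Moore \cite{ALM} showed that it does not: there are two $\Pi_2$ sentences, each forceable with $\CH$, which jointly refute it. We treat the remaining case, $2^{\aleph_0}>\aleph_2$.

A colouring $e:[\omega_1]^2\to 2$ is \emph{coherent} if $\{\alpha<\delta: e(\alpha,\delta)\neq e(\alpha,\gamma)\}$ is finite for all $\delta<\gamma<\omega_1$. A set $X$ is \emph{$i$--homogeneous} if $e$ is constantly $i$ on $[X]^2$.

\begin{definition}
$\Hom$ is the statement that for every coherent $e:[\omega_1]^2\to 2$, some club of $\omega_1$ is a countable union of homogeneous sets.
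\end{definition}

This is a relative of Measuring. If $X$ is uncountable and homogeneous, then each $X\cap\delta$ is, modulo a finite set, contained in or disjoint from $\{\alpha<\delta:e(\alpha,\delta)=1\}$.

The second sentence says that reals can be coded by functions from $\omega_1$ to $\omega_1$. A \emph{key} is a pair $K=((C_\delta)_{0<\delta<\omega_1},\varphi)$ such that

\begin{itemize}
\item[(i)] $C_{\delta+1}=\{\delta\}$, and $C_\delta$ is a cofinal subset of $\delta$ of order type $\omega$ if $\delta$ is a limit;
\item[(ii)] $\varphi:[\omega_1]^2\to[\omega]^{<\omega}$, and for all uncountable $A,B\sub\omega_1$ and all $s\in[\omega]^{<\omega}$ there are $\xi\in A$ and $\beta\in B$ with $\xi<\beta$ and $\varphi(\xi,\beta)=s$.
\end{itemize}

Keys exist in $\ZFC$ by Moore's theorem $\omega_1\not\to[\omega_1;\omega_1]^2_\omega$ \cite{MooreL}. Given a key, define $k(\alpha,\xi,\delta)$ for $\alpha<\xi<\delta<\omega_1$ by recursion on $\delta$:
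$$k(\alpha,\xi,\delta)=\begin{cases}\varphi(\xi,\delta)&\text{if }C_\delta\cap[\alpha,\xi]\neq\emptyset,\\ k(\alpha,\xi,\min(C_\delta\setminus\xi))&\text{otherwise.}\end{cases}$$
Thus we follow Todor\v cevi\'c's walk \cite{Walks} from $\delta$ towards $\xi$, and apply $\varphi$ when a ladder first meets $[\alpha,\xi]$.

Call $h:\omega_1\to\omega_1$ \emph{progressive} if $h(\alpha)>\alpha$ for all $\alpha$, and let $D_h$ be the club of nonzero limit ordinals closed under $h$. For progressive $h$ and $n<\omega$ define $e^{h,n}:[\omega_1]^2\to2$ by
$$e^{h,n}(\alpha,\gamma)=1\iff \alpha\in D_h,\ h(\alpha)<\gamma\text{ and }n\in k(\alpha,h(\alpha),\gamma).$$

\begin{definition}
A progressive $h$ \emph{codes} $r\in2^\omega$, relative to a given key, if for every $n$ the club $D_h$ is a countable union of sets that are $r(n)$--homogeneous for $e^{h,n}$. $\Code$ is the statement that, relative to every key, every $r\in 2^\omega$ is coded by some function.
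\end{definition}

Being a key is a $\Pi_1$ property, so both $\Hom$ and $\Code$ are $\Pi_2$ sentences. We can now state the result.

\begin{theorem}\label{main}\mbox{}
\begin{itemize}
\item[(1)] The Bounded Proper Forcing Axiom $\BPFA$ implies $\Code$ and $\Hom$.
\item[(2)] $\Code$ and $\Hom$ together imply $2^{\aleph_0}\leq\aleph_2$.
\item[(3)] Assume $\CH$, and let $\lambda$ be regular with $\lambda^{\aleph_1}=\lambda$. Then some proper poset with the $\aleph_2$--chain condition forces $\Code$ and $2^{\aleph_0}=\lambda$.
\item[(4)] Let $\kappa$ be an inaccessible limit of supercompact cardinals, and let $\lambda\geq\kappa$ be regular with $\lambda^{<\kappa}=\lambda$. Then some semiproper poset with the $\kappa$--chain condition forces $\Hom$, $\MA_{\aleph_1}$, $\kappa=\aleph_2$ and $2^{\aleph_0}=\lambda$.
\end{itemize}
\end{theorem}

\begin{corollary}
Suppose there is an inaccessible limit of supercompact cardinals. Then there are two $\Pi_2$ sentences, each forceable together with $2^{\aleph_0}=\aleph_3$, whose conjunction implies $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$. In particular, no model of $\ZFC+2^{\aleph_0}>\aleph_2$ satisfies every $\Pi_2$ sentence that can be forced together with $2^{\aleph_0}>\aleph_2$.
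\end{corollary}

The two sentences are $\Code$ and $\Hom\wedge\MA_{\aleph_1}$. For the first, force $\CH$ and $2^{\aleph_1}=\aleph_2$ and apply (3) with $\lambda=\aleph_3$. For the second, apply (4) with $\lambda=\kappa^+$. Larger values of the continuum are obtained in the same way.

The usual derivations of $2^{\aleph_0}=\aleph_2$ from $\BPFA$ (\cite{MRP}, \cite{CV}) use ordinals below $\omega_2$ as codes. Such a proof has two parts: every object has a code, and each ordinal codes few objects. The second part is automatic for ordinals, so the first already bounds the continuum. With functions as codes, the second part becomes a separate hypothesis, and each part can be forced without the other. The closest precedent is Moore's theorem \cite{MooreOCA} that the open colouring axioms of Todor\v cevi\'c and of Abraham--Rubin--Shelah jointly imply $2^{\aleph_0}=\aleph_2$. He too uses one partition axiom to produce codes and another to count them. But his proof applies Todor\v cevi\'c's axiom to a set of size $\aleph_2$, so it does not give a pair of $\Pi_2$ sentences.

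For (4) we use preassignment of colours, a method due to Abraham, Rubin and Shelah \cite{ARS} and taken past $2^{\aleph_0}=\aleph_2$ by Gilton and Neeman \cite{GN}. We obtain preassignments for $\lambda$ many colourings at once from the saturation of the nonstationary ideal $\NS$ on $\omega_1$. The countable chain condition is then maintained by building the iteration along a tower of models of Martin's Maximum.

Section \ref{bound} proves (2). Section \ref{first} deals with $\Code$ and Section \ref{second} with $\Hom$; each first analyses a single step, which gives half of (1), and then iterates. Section \ref{last} shows that (4) needs some large cardinal hypothesis.

Notation is as in \cite{Jech}. We write $\delta_N$ for $N\cap\omega_1$, and $\equiv$ for congruence modulo $2$. Posets have a largest element. $\PFA^+$ and $\MM^+$ are the versions of $\PFA$ and of Martin's Maximum in which the filter must also interpret one given name for a stationary subset of $\omega_1$ as a stationary set. Apart from Moore's colouring and textbook material, we use the following results.

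\begin{itemize}
\item[(A)] (Bagaria \cite{Bagaria}) Under $\BPFA$, every $\Sigma_1$ statement with parameters in $H(\omega_2)$ that can be forced by a proper poset is true.
\item[(B)] (Baumgartner \cite[\S4]{Baumgartner}) Under $\CH$, a countable support iteration of $\sigma$--closed, $\aleph_1$--linked, well--met posets has the $\aleph_2$--c.c. (A poset is well--met if any two compatible conditions have a greatest lower bound.)
\item[(C)] (Foreman--Magidor--Shelah \cite{FMS}) If $\mu$ is supercompact, then a semiproper poset of size $\mu$ forces $\MM^+$ and $2^{\aleph_1}=\aleph_2=\mu$.
\item[(D)] (\cite[Corollary 17]{FMS}) Under Martin's Maximum, every c.c.c.\ poset forces that $\NS$ is $\aleph_2$--saturated.
\end{itemize}

\section{Proving Theorem \ref{main}: The upper bound}\label{bound}

Fix a key $K$ for this section. Only the following two properties of $k$ will be used.

\begin{lemma}\label{k}\mbox{}
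\begin{itemize}
\item[(a)] If $\delta\leq\gamma<\omega_1$ and $\delta$ is a nonzero limit, then there is $\eta<\delta$ such that $k(\alpha,\xi,\gamma)=k(\alpha,\xi,\delta)$ whenever $\eta\leq\alpha<\xi<\delta$.
\item[(b)] Let $N\prec H(\theta)$ be countable with $K\in N$. If $\alpha<\delta_N$, $X\in N$ is an uncountable subset of $\omega_1$, and $s\in[\omega]^{<\omega}$, then $k(\alpha,\xi,\delta_N)=s$ for some $\xi\in X\cap(\alpha,\delta_N)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Use induction on $\gamma$. If $\gamma>\delta$, take $\eta_0<\delta$ above the finite set $C_\gamma\cap\delta$ and let $\gamma'=\min(C_\gamma\setminus\delta)$. For $\eta_0\leq\alpha<\xi<\delta$ we have $k(\alpha,\xi,\gamma)=k(\alpha,\xi,\gamma')$, and $\delta\leq\gamma'<\gamma$.

(b) Let $X'$ be the part of $X$ above $\min(C_{\delta_N}\setminus\alpha)$. Then $X'\in N$. By (ii), the set of $\beta$ such that $\varphi(\xi,\beta)\neq s$ for all $\xi\in X'\cap\beta$ is countable. It belongs to $N$, so it does not contain $\delta_N$. Take $\xi\in X'\cap\delta_N$ with $\varphi(\xi,\delta_N)=s$. Since $C_{\delta_N}$ meets $[\alpha,\xi]$, we get $k(\alpha,\xi,\delta_N)=s$.
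\end{proof}

\begin{lemma}\label{coherent}
Every $e^{h,n}$ is coherent.
\end{lemma}

\begin{proof}
Suppose $\alpha_0<\alpha_1<\dots<\delta<\gamma$ and $e^{h,n}(\alpha_i,\delta)\neq e^{h,n}(\alpha_i,\gamma)$ for all $i<\omega$. Every $\alpha_i$ is then in $D_h$, so $h(\alpha_i)<\alpha_{i+1}$. Let $\epsilon=\sup_i\alpha_i$. By Lemma \ref{k}(a), for large $i$ both $k(\alpha_i,h(\alpha_i),\delta)$ and $k(\alpha_i,h(\alpha_i),\gamma)$ equal $k(\alpha_i,h(\alpha_i),\epsilon)$. This is a contradiction.
\end{proof}

For progressive $f$, let $R_f$ be the set of reals coded by some $h$ such that $\{\alpha:h(\alpha)\leq f(\alpha)\}$ is stationary.

\begin{lemma}\label{few}
$\Hom$ implies $|R_f|\leq\aleph_1$.
\end{lemma}

\begin{proof}
Choose functions $g_j$, for $j<\omega$, with $\{g_j(\alpha):j<\omega\}=(\alpha,f(\alpha)]$ for all $\alpha$. By $\Hom$ and Lemma \ref{coherent} there is a club $C$ which, for all $j$ and $n$, has a partition into countably many sets homogeneous for $e^{g_j,n}$. Attach to each piece a colour for which it is homogeneous. For $\alpha\in C$ let $r_{j,\alpha}(n)$ be the colour of the piece containing $\alpha$. We show that every $r\in R_f$ is one of the reals $r_{j,\alpha}$.

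Let $h$ witness $r\in R_f$. For some $j$ the set
$$Z=\{\alpha\in C\cap D_h\cap D_{g_j}:h(\alpha)=g_j(\alpha)\}$$
is stationary. For each $n$, the colourings $e^{h,n}$ and $e^{g_j,n}$ agree on $[Z]^2$. So $Z$ is a countable union of sets that are $r(n)$--homogeneous for $e^{g_j,n}$. Each of these has at most one point in any piece of colour $1-r(n)$. Hence $r_{j,\alpha}(n)=r(n)$ for all but countably many $\alpha\in Z$. As $Z$ is uncountable, $r_{j,\alpha}=r$ for some $\alpha\in Z$.
\end{proof}

\begin{corollary}
$\Code$ and $\Hom$ together imply $2^{\aleph_0}\leq\aleph_2$.
\end{corollary}

\begin{proof}
Suppose $2^{\aleph_0}>\aleph_2$. Take distinct reals $r_i$, for $i<\omega_2$, and let $h_i$ code $r_i$. By Lemma \ref{few} there is a real $r\notin\bigcup_{i<\omega_2}R_{h_i}$. Let $h$ code $r$. For every $i$ we have $h_i<h$ on a club, and so $r_i\in R_h$. This contradicts Lemma \ref{few}.
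\end{proof}

\section{Proving Theorem \ref{main}: The first construction}\label{first}

\subsection{Finite approximations to homogeneous partitions}

Both constructions use the following posets. For a colouring $e:[\omega_1]^2\to2$, let $A(e)$ be the set of finite partial functions $q:\omega_1\to\omega$ such that $e(\alpha,\gamma)\equiv q(\alpha)$ whenever $\alpha<\gamma$ and $q(\alpha)=q(\gamma)$. For $D\sub\omega_1$ and a function $E$ into $2$ defined on $D$, let
$$Q(e,E,D)=\{q\in A(e):\dom(q)\sub D\text{ and }q(\alpha)\equiv E(\alpha)\text{ for all }\alpha\in\dom(q)\},$$
ordered by reverse inclusion. Any $\alpha\in D$ can be added to the domain of a condition by giving it an unused value of the right parity. So this poset partitions $D$ into countably many sets, and the one containing $\alpha$ is $E(\alpha)$--homogeneous. The \emph{support} of a finite tuple of such functions is the union of their domains. The next fact is immediate.

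\begin{fact}\label{amalg}
Let $q,q'\in A(e)$ and $\eta\leq\delta$, with $\dom(q')\sub\delta$ and $q\restr\delta=q'\restr\eta$. Suppose $e(\alpha,\gamma)=e(\alpha,\delta)\equiv q'(\alpha)$ for all $\alpha\in\dom(q')\setminus\eta$ and $\gamma\in\dom(q)\setminus\delta$. Then $q\cup q'\in A(e)$.
\end{fact}

\subsection{A forcing notion for coding a real}

Given a key, a progressive $h$ and $r\in 2^\omega$, let $Q(h,r)$ be the finite support product of the posets $Q(e^{h,n},r(n),D_h)$ for $n<\omega$, where $r(n)$ stands for a constant function. If $Q(h,r)$ is c.c.c., then it forces that $h$ codes $r$. We will see that it is c.c.c.\ when $h$ is generic for the following variant of Hechler forcing on $\omega_1$.

Conditions in $\mathbb D$ are pairs $(t,F)$, where $t\in{}^{<\omega_1}\omega_1$, $t(\alpha)>\alpha$ for all $\alpha\in\dom(t)$, and $F:{}^{<\omega_1}\omega_1\to\omega_1$. We let $(t',F')\leq(t,F)$ if $t\sub t'$, $F\leq F'$ pointwise, and
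$$t'(\alpha)>F(t'\restr\alpha)\quad\text{for all }\alpha\in\dom(t')\setminus\dom(t).$$
The union of the first coordinates of a generic filter is a progressive function $h$. Taking unions of first coordinates and suprema of second coordinates shows that $\mathbb D$ is $\sigma$--closed and well--met. Conditions with the same first coordinate are compatible, so $\mathbb D$ is $\aleph_1$--linked under $\CH$.

In the next two lemmas, $P$ is a c.c.c.\ poset, $G$ is $P$--generic over $V$, and \emph{$V\cap\omega^\omega$ is nonmeagre in $V[G]$}. We fix a key $K$ of $V[G]$, and let $h$ be generic over $V[G]$ for $\mathbb D=\mathbb D^V$. Since $\sigma$--closed forcing preserves the c.c.c., $\omega_1$ is preserved in $V[G][h]=V[h][G]$.

\begin{lemma}\label{generic}
Let $s\in[\omega]^{<\omega}$ and $0<m<\omega$. Let $A\in V[G][h]$ be a set of increasing $m$--tuples of countable ordinals whose first entries are unbounded in $\omega_1$. Then there is a limit ordinal $\delta>0$ such that for every $\eta<\delta$ some $(\alpha_1,\dots,\alpha_m)\in A$ satisfies
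\begin{equation}\tag{$*_\eta$}
\eta<\alpha_1,\text{ and }h(\alpha_i)<\delta\text{ and }k(\alpha_i,h(\alpha_i),\delta)=s\text{ for all }i.
\end{equation}
\end{lemma}

\begin{proof}
Work in $V[G]$, and let $d_0\in\mathbb D$ force that $\dot A$ is a set as in the statement. Take a countable $N\prec H(\theta)^V$ in $V$, with $\theta$ large, containing $P$, $\mathbb D$, $d_0$ and $P$--names for $K$ and $\dot A$. Let $\delta=\delta_N$. Since $P$ is c.c.c., $N[G]\cap V=N$. Let $Y$ be the set of extensions of $d_0$ in $N$.

\begin{claim}
For every $\eta<\delta$, the set $O_\eta$ of $d\in Y$ forcing that some member of $\dot A$ satisfies $(*_\eta)$ is dense in $Y$.
\end{claim}

\begin{proof}
Fix $d=(t_0,F_0)\in Y$. We define sets $\Gamma_j$ of pairs $(u,a)$, where $u\in({}^{<\omega_1}\omega_1)^V$ and $a$ is an increasing $j$--tuple from $\dom(u)$, by downward recursion on $j\leq m$. Put $(u,a)\in\Gamma_m$ if the entries of $a$ are above $\eta$ and some $(t,F)\leq d$ with $u\sub t$ forces $a\in\dot A$. For $j<m$, put $(u,a)\in\Gamma_j$ if there is $v\supseteq u$ in $V$ such that
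$$X(v,a)=\{\xi:(v^\frown\xi,\ a^\frown\dom(v))\in\Gamma_{j+1}\}$$
is uncountable. These sets belong to $N[G]$.

We first show that $(\emptyset,\emptyset)\in\Gamma_0$. For each $v$ there are only countably many sets $X(v,a)$. As $P$ is c.c.c., there is $F_1\geq F_0$ in $V$ such that $F_1(v)$ bounds every $X(v,a)$ that is countable. Take $(t,F)\leq(t_0,F_1)$ forcing $a=(\alpha_1,\dots,\alpha_m)\in\dot A$, where $\alpha_1$ is above $\eta$ and $\dom(t_0)$, and $\alpha_m\in\dom(t)$. Let $u_0=\emptyset$, and $u_j=t\restr(\alpha_j+1)$ for $j>0$. Then $(u_m,a)\in\Gamma_m$. Suppose $(u_{j+1},a\restr(j+1))\in\Gamma_{j+1}$, and let $v=t\restr\alpha_{j+1}$. The set $X(v,a\restr j)$ contains $t(\alpha_{j+1})$, which is above $F_1(v)$. So this set is uncountable, and $(u_j,a\restr j)\in\Gamma_j$. After $m$ steps we reach $(\emptyset,\emptyset)\in\Gamma_0$.

Now we go back up inside $N$. Suppose $j<m$ and $(u,a)\in\Gamma_j\cap N$. By elementarity there is $v\supseteq u$ in $N$ with $X(v,a)$ uncountable. Let $\alpha=\dom(v)$. Lemma \ref{k}(b), applied to $N[G]$, gives $\xi\in X(v,a)\cap(\alpha,\delta)$ with $k(\alpha,\xi,\delta)=s$. Then $(v^\frown\xi,a^\frown\alpha)\in\Gamma_{j+1}\cap N$. Starting from $(\emptyset,\emptyset)$ we arrive at a member of $\Gamma_m\cap N$. A condition in $N$ witnessing its membership in $\Gamma_m$ extends $d$ and belongs to $O_\eta$.
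\end{proof}

In $V$, fix for each $d\in Y$ a map from $\omega$ onto the extensions of $d$ in $Y$. Every $x\in\omega^\omega$ then describes a descending sequence in $Y$ starting at $d_0$. By the claim, for comeagre many $x$ this sequence meets every $O_\eta$. Some such $x$ is in $V$. Its sequence is in $V$ and so has a lower bound in $\mathbb D$. This lower bound forces that $\delta$ is as required.
\end{proof}

\begin{lemma}\label{codeccc}
For every $r\in2^\omega\cap V[G]$, the poset $Q(h,r)$ is c.c.c.\ in $V[G][h]$.
\end{lemma}

\begin{proof}
Consider an uncountable set of conditions. We may assume that they have the form $(q_n)_{n<n^*}$ for a fixed $n^*$, that their supports form a $\Delta$--system whose root is an initial segment of each, that they agree on the root, and that the remaining parts of the supports, the \emph{tails}, have a fixed size $m>0$. Apply Lemma \ref{generic} to the set of tails and to $s=\{n<n^*:r(n)=1\}$, obtaining $\delta$.

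Pick a condition $q$ from our set with tail above $\delta$. By Lemma \ref{coherent} there is $\eta<\delta$ above the root such that $e^{h,n}(\alpha,\gamma)=e^{h,n}(\alpha,\delta)$ whenever $n<n^*$, $\eta\leq\alpha<\delta$ and $\gamma$ is in the tail of $q$. Pick $q'$ from our set with tail satisfying $(*_\eta)$. For $\alpha$ in this tail and $n<n^*$ we have $e^{h,n}(\alpha,\delta)=r(n)$. By Fact \ref{amalg}, $q$ and $q'$ are compatible.
\end{proof}

\begin{corollary}
$\BPFA$ implies $\Code$.
\end{corollary}

\begin{proof}
By Lemma \ref{codeccc} with $P$ trivial, $\mathbb D*Q(\dot h,r)$ is proper. It forces the $\Sigma_1$ statement that $r$ has a code. Now apply (A).
\end{proof}

\subsection{The iteration}

To use Lemma \ref{codeccc} repeatedly we must keep the ground model reals nonmeagre. We do so by preserving a \emph{Luzin set}, that is, an uncountable $L\sub\omega^\omega$ having countable intersection with every closed nowhere dense set.

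\begin{lemma}\label{luzin}
Let $L$ be a Luzin set.
\begin{itemize}
\item[(a)] If $Q(h,r)$ is c.c.c., then it forces that $L$ is Luzin.
\item[(b)] If $(P_\gamma)_{\gamma\leq\beta}$ is a finite support c.c.c.\ iteration, $\beta$ is a limit, and each $P_\gamma$ with $\gamma<\beta$ forces that $L$ is Luzin, then so does $P_\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
In both cases let $\dot F$ name a closed nowhere dense set.

(a) For each $u\in\omega^{<\omega}$ choose a maximal antichain of conditions each of which forces $[u']\cap\dot F=\emptyset$ for some specific $u'\supseteq u$. Let $\delta<\omega_1$ bound the supports of all these conditions, and let $Q_\delta$ be the set of conditions with support contained in $\delta$. For $q\in Q(h,r)$, let $U_q$ be the union of the sets $[u']$ that are forced to miss $\dot F$ by some member of $Q_\delta$ compatible with $q$. Then $U_q$ is dense open, and $q$ does not force any $x\in U_q$ into $\dot F$.

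The set of members of $Q_\delta$ compatible with $q$ is determined by the restriction of $q$ to $\delta$ and by the finitely many triples $(n,\,q_n(\gamma),\,e^{h,n}(\cdot,\gamma)\restr\delta)$ with $\gamma\in\dom(q_n)\setminus\delta$. By coherence there are countably many possibilities for these data. So there are countably many sets $U_q$. All but countably many $x\in L$ lie in all of them, and no condition forces such an $x$ into $\dot F$.

(b) This is standard. If $\beta$ has uncountable cofinality, every real appears at an earlier stage. Suppose $\beta$ has countable cofinality and, for uncountably many $x\in L$, some $p_x$ forces $x\in\dot F$. There is $\gamma<\beta$ with $p_x\in P_\gamma$ for uncountably many $x$. By the c.c.c., some $P_\gamma$--generic $G$ contains $p_x$ for uncountably many $x$. In $V[G]$, the reals forced into $\dot F$ by the quotient form a closed nowhere dense set, and it has uncountable intersection with $L$. This is a contradiction.
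\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
By $\CH$, fix a Luzin set $L$. Let $\mathbb S$ be the countable support iteration of $\mathbb D$ of length $\lambda$. It is $\sigma$--closed, has the $\aleph_2$--c.c.\ by (B), and has a dense subset of size $\lambda$. Let $H$ be $\mathbb S$--generic, let $V_\beta=V[H\restr\beta]$, and let $h_\beta$ be the function added at stage $\beta$.

We define a finite support iteration $(P_\beta)_{\beta\leq\lambda}$ with $(P_\gamma)_{\gamma\leq\beta}\in V_\beta$. At stage $\beta$, bookkeeping provides $P_\beta$--names in $V_\beta$ for a key $K_\beta$ and a real $r_\beta$. The next iterand is $Q(h_\beta,r_\beta)$, computed from $K_\beta$. We use only conditions whose coordinates are check names, so all conditions come from a fixed set of size $\lambda$ in $V$.

The bookkeeping is as follows. Since $\lambda^{\aleph_1}=\lambda$, we can list in $V$, with each item repeated cofinally often, $\lambda$ many $\mathbb S$--names that cover all possible nice $P_\lambda$--names of size $\aleph_1$ for pairs $(K,r)$. If the $\beta$-th item depends only on $H\restr\beta$ and yields a $P_\beta$--name, we let $(K_\beta,r_\beta)$ be its value whenever this is a key and a real. In all other cases we use an arbitrary key and real.

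We check by induction that $P_\beta$ is c.c.c.\ in $V_\beta$ and keeps $L$ Luzin. Both statements pass to all later models $V_\gamma$, because $\sigma$--closed forcing preserves the c.c.c.\ and adds no nice names for reals. At limits we use Lemma \ref{luzin}(b). At successors, $L$ witnesses that the reals of $V_\beta$ remain nonmeagre after forcing with $P_\beta$. So Lemma \ref{codeccc} applies over $V_\beta$, and then so does Lemma \ref{luzin}(a).

Thus $\mathbb S*\dot P_\lambda$ is proper and has the $\aleph_2$--c.c. It adds Cohen reals at cofinally many stages, and counting nice names gives $2^{\aleph_0}=\lambda$. Finally, let $K$ be a key and $r$ a real in the final model. They appear at some stage below $\lambda$, and being a key is downward absolute. Hence $(K,r)=(K_\beta,r_\beta)$ for some $\beta$, and $h_\beta$ codes $r$ relative to $K$.
\end{proof}

\section{Proving Theorem \ref{main}: The second construction}\label{second}

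\subsection{Preassigning colours}

Let $\vec e=(e_j)_{j<l}$ be a finite sequence of coherent colourings, and write $\vec e(\alpha,\gamma)$ for $(e_j(\alpha,\gamma))_{j<l}\in2^l$. We use the same convention for a sequence $\vec E=(E_j)_{j<l}$ of functions from $\omega_1$ to $2$.

\begin{definition}
Let $\sigma\in2^l$.
\begin{itemize}
\item[(a)] $Z\sub\omega_1$ \emph{omits} $\sigma$ if $\{\alpha\in Z\cap\gamma:\vec e(\alpha,\gamma)=\sigma\}$ is finite for every $\gamma<\omega_1$.
\item[(b)] For countable $M\prec H(\omega_2)$ with $\vec e\in M$, $\sigma$ is \emph{$M$--admissible} if no $Z\in M$ with $\delta_M\in Z$ omits $\sigma$.
\item[(c)] $(\vec e,\vec E)$ is \emph{balanced} if, for every $\sigma$, no stationary subset of $\{\alpha:\vec E(\alpha)=\sigma\}$ omits $\sigma$.
\end{itemize}
\end{definition}

\begin{fact}\label{adm}
Let $M\prec H(\omega_2)$ be countable with $\vec e\in M$. Then some $\sigma$ is $M$--admissible. If $(\vec e,\vec E)\in M$ is balanced, then $\vec E(\delta_M)$ is $M$--admissible.
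\end{fact}

\begin{proof}
A subset of $\omega_1$ that belongs to $M$ and contains $\delta_M$ is stationary. If no $\sigma$ were admissible, intersecting the witnesses would give an infinite set omitting every $\sigma$, which is impossible. If $Z$ witnessed that $\sigma=\vec E(\delta_M)$ is not admissible, then $\{\alpha\in Z:\vec E(\alpha)=\sigma\}$ would be a stationary set omitting $\sigma$.
\end{proof}

\begin{lemma}\label{saturated}
Suppose $\NS$ is $\aleph_2$--saturated. Then one can assign a function $E_e:\omega_1\to2$ to every coherent colouring $e$ so that $((e_j)_{j<l},(E_{e_j})_{j<l})$ is balanced for every finite sequence $(e_j)_{j<l}$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the set of coherent colourings, and let $U$ be generic for $\mathcal P(\omega_1)/\NS$. In $V[U]$ we look for $x\in2^{\mathcal E}$ such that, for every $Z\in U$ and every finite sequence $\vec e$ from $\mathcal E$, the set $Z$ does not omit $(x(e_j))_j$ in the sense of $V$. Each of these requirements is a clopen condition on $x$.

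Given finitely many requirements, let $Z$ be the intersection of the sets involved and take $\gamma<\omega_1^V$ with $Z\cap\gamma$ infinite. There is an infinite subset of $Z\cap\gamma$ on which $e(\cdot,\gamma)$ is constant for each colouring $e$ involved. These constants satisfy the given requirements. So $x$ exists by compactness.

Let $\dot x$ be a name for it. By saturation $\mathcal P(\omega_1)/\NS$ is complete, so the Boolean value of $\dot x(e)=1$ is represented by a subset of $\omega_1$. Let $E_e$ be its characteristic function. If $Z$ is stationary and $(E_{e_j}(\alpha))_j=\sigma$ for all $\alpha\in Z$, then $Z$ forces both $Z\in\dot U$ and $(\dot x(e_j))_j=\sigma$. Hence $Z$ does not omit $\sigma$.
\end{proof}

Let $A(\vec e)=\prod_{j<l}A(e_j)$. Two members $\vec q$, $\vec q\,'$ are compatible if $q_j\cup q'_j\in A(e_j)$ for all $j$. Let $\mathcal N$ be a finite $\in$--chain of countable elementary submodels of $H(\omega_2)$ containing $\vec e$. We call $\vec q\in A(\vec e)$ \emph{$\mathcal N$--admissible} if every point of its support is $\delta_M$ for some $M\in\mathcal N$, and for each such $M$ there is an $M$--admissible $\sigma$ with $q_j(\delta_M)\equiv\sigma(j)$ whenever $q_j(\delta_M)$ is defined.

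\begin{lemma}\label{reflect}
Suppose $\vec q$ is $\mathcal N$--admissible, $N\in\mathcal N$, $W\in N$ and $\vec q\in W\sub A(\vec e)$. Then $\vec q$ is compatible with a member of $W\cap N$.
\end{lemma}

\begin{proof}
Let $\delta=\delta_N$, and let $\delta_1<\dots<\delta_m$ be the points of the support of $\vec q$ that are at least $\delta$. We may assume $m>0$. Let $N_i\in\mathcal N$ and $\sigma_i$ witness admissibility at $\delta_i$. Choose $\eta<\delta$ above the rest of the support such that $\vec e(\alpha,\delta_i)=\vec e(\alpha,\delta)$ for all $\alpha\in[\eta,\delta)$ and all $i$.

Let $W_m$ be the set of increasing tuples $(\alpha_1,\dots,\alpha_m)$ above $\eta$ such that replacing each $\delta_i$ by $\alpha_i$ turns $\vec q$ into a member of $W$. For $0<i\leq m$ let
$$W_{i-1}=\{u:\{\alpha:u^\frown\alpha\in W_i\}\text{ does not omit }\sigma_i\}.$$
All these sets are in $N$. By downward induction, $(\delta_1,\dots,\delta_i)\in W_i$. Indeed, if this holds for $i$, then $\{\alpha:(\delta_1,\dots,\delta_{i-1},\alpha)\in W_i\}$ belongs to $N_i$ and contains $\delta_i$, so it does not omit $\sigma_i$. In particular $\emptyset\in W_0$.

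Suppose $u\in W_{i-1}\cap N$. By elementarity there is $\gamma<\delta$ such that infinitely many $\alpha<\gamma$ satisfy $u^\frown\alpha\in W_i$ and $\vec e(\alpha,\gamma)=\sigma_i$. By coherence, one of them satisfies $\vec e(\alpha,\delta)=\sigma_i$. In this way we find $(\alpha_1,\dots,\alpha_m)\in W_m\cap N$ with $\vec e(\alpha_i,\delta)=\sigma_i$ for all $i$. The corresponding member of $W\cap N$ is compatible with $\vec q$ by Fact \ref{amalg}.
\end{proof}

\subsection{Adding a club with side conditions}

For $x\in H(\omega_2)$ let $R_x$ be the following version of Baumgartner's forcing for adding a club \cite{BaumgartnerPFA}, with models as side conditions as in \cite{Todorcevic}. A condition is a pair $\rho=(\mathcal N,I)$. Here $\mathcal N$ is a finite $\in$--chain of countable elementary submodels of $H(\omega_2)$ containing $x$, and $I$ is a finite set of intervals $(\beta,\gamma]\sub\omega_1$ containing no $\delta_M$ with $M\in\mathcal N$. The order is reverse inclusion in both coordinates.

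If $N\in\mathcal N$, then $\rho\restr N=(\mathcal N\cap N,I\cap N)$ is a condition in $N$. Every extension of $\rho\restr N$ in $N$ is compatible with $\rho$: the intervals in $I\setminus N$ lie above $\delta_N$, so the coordinatewise union is a condition. Also, $N$ can be added to any condition in $N$. It follows that $R_x$ is proper. Let $D$ be the set of all $\delta_M$ with $M$ occurring in the generic filter. It is unbounded. It is also closed, since if a limit ordinal $\gamma$ is not $\delta_M$ for any $M\in\mathcal N$, we can add an interval $(\beta,\gamma]$ to $I$.

A \emph{system} is a tuple $\mathbf S=(P,(\dot e_j,\dot E_j)_{j<l})\in H(\omega_2)$, where $P$ is a c.c.c.\ poset, each $\dot e_j$ is a $P$--name for a coherent colouring, and each $\dot E_j$ is a $P$--name for a function from $\omega_1$ to $2$. It is \emph{balanced} if $P$ forces that $(\vec e,\vec E)$ is balanced. Let $\mathbb A(\mathbf S)$ consist of the pairs $(p,\vec q)$ such that $p\in P$ forces $\vec q\in A(\vec e)$, ordered coordinatewise. For $C\sub\omega_1$ let
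$$\mathbb B(\mathbf S,C)=\{(p,\vec q):p\text{ forces }q_j\in Q(\dot e_j,\dot E_j,C)\text{ for all }j<l\}.$$
This is a dense subset of $P*\prod_jQ(\dot e_j,\dot E_j,C)$. Two of its members are compatible in it if and only if they are compatible in $\mathbb A(\mathbf S)$.

If $M\prec H(\omega_2)$ is countable, $\mathbf S\in M$ and $G$ is $P$--generic, then $M[G]\prec H(\omega_2)^{V[G]}$ and $M[G]\cap V=M$. Call $(p,\vec q)\in\mathbb A(\mathbf S)$ \emph{$\mathcal N$--admissible} if $p$ forces that $\vec q$ is $\{M[\dot G]:M\in\mathcal N\}$--admissible.

\begin{lemma}\label{side}
Let $\mathbf S$ be a system definable from $x$ in $H(\omega_2)$. In an extension by $R_x$, let $\mathbb A^*$ be the set of members of $\mathbb A(\mathbf S)$ that are $\mathcal N$--admissible for some $(\mathcal N,I)$ in the generic filter. Then $\mathbb A^*$ contains no uncountable antichain of $\mathbb A(\mathbf S)$. In particular, if $\mathbf S$ is balanced, then $\mathbb B(\mathbf S,D)$ is c.c.c.\ in this extension.
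\end{lemma}

\begin{proof}
Suppose $\rho_0$ forces that $\dot A\sub\mathbb A^*$ is an uncountable antichain. Take a countable $N^*\prec H(\theta)$, with $\theta$ large, containing $x$, $\rho_0$ and $\dot A$, and let $N=N^*\cap H(\omega_2)$. There are $\rho=(\mathcal N,I)\leq\rho_0$ with $N\in\mathcal N$, and an $\mathcal N$--admissible $a=(p,\vec q)\notin N$, such that $\rho$ forces $a\in\dot A$. Let $W$ be the set of members of $\mathbb A(\mathbf S)$ forced into $\dot A$ by some extension of $\rho\restr N$. Then $a\in W$, and $W\in N$ since $|W|\leq\aleph_1$.

Let $G$ be $P$--generic over $V$ with $p\in G$. Apply Lemma \ref{reflect} in $V[G]$ to $N[G]$ and to the set of $\vec q\,'$ such that $(p',\vec q\,')\in W$ for some $p'\in G$. By elementarity we get $a'=(p',\vec q\,')\in W\cap N$ with $p'\in G$ and $\vec q\,'$ compatible with $\vec q$. Hence $a$ and $a'$ are compatible in $\mathbb A(\mathbf S)$.

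Back in $V$, some $\rho'\leq\rho\restr N$ in $N$ forces $a'\in\dot A$. A common extension of $\rho$ and $\rho'$ puts two distinct compatible conditions into $\dot A$, a contradiction. The last assertion follows because $\mathbb B(\mathbf S,D)\sub\mathbb A^*$ for balanced $\mathbf S$, by Fact \ref{adm}.
\end{proof}

\begin{corollary}
$\BPFA$ implies $\Hom$.
\end{corollary}

\begin{proof}
Let $e$ be coherent and force with $R_e$. For each model $M$ in the generic filter let $E(\delta_M)$ be an $M$--admissible colour for $e$, which exists by Fact \ref{adm}. By Lemma \ref{side} with $P$ trivial, $Q(e,E,D)$ is c.c.c. So a proper poset makes a club into a countable union of homogeneous sets. Apply (A).
\end{proof}

This completes the proof of Theorem \ref{main}(1). For (4) we need a form of Lemma \ref{side} that survives further forcing. The \emph{product} of two systems is the product of their posets, together with the concatenation of their sequences of names. Under $\MA_{\aleph_1}$ it is again a system.

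\begin{lemma}\label{product}
$(\PFA^+)$ The product of two balanced systems is balanced.
\end{lemma}

\begin{proof}
We start with a statement about one system.

\begin{claim}
Let $\mathbf S$ be a balanced system with poset $P$, and let $S\sub\omega_1$ be stationary. Suppose $p_\alpha\in P$ forces $\vec E(\alpha)=\sigma$ for each $\alpha\in S$. Then there is a stationary $S'\sub S$ such that for all $\alpha<\gamma$ in $S'$, some common extension of $p_\alpha$ and $p_\gamma$ forces $\vec e(\alpha,\gamma)=\sigma$.
\end{claim}

\begin{proof}
We are asking for a stationary clique in a certain graph on $S$. By $\PFA^+$ it is enough to add one by proper forcing.

First force with $R_{\mathbf S}$. Then $S$ is still stationary and $\mathbb B(\mathbf S,D)$ is c.c.c., and hence so is $P$. Some $p\in P$ forces that $S^*=\{\alpha\in S:p_\alpha\in\dot G\}$ is stationary. Otherwise, by the c.c.c., a single club would be forced to miss $S^*$, although it contains some $\alpha\in S$. Now force with $P$ below $p$, and then with the c.c.c.\ poset $\prod_jQ(e_j,E_j,D)$. This adds functions $g_j:D\to\omega$ and keeps $S^*$ stationary. Take a stationary $S'\sub S^*\cap D$ on which every $g_j$ is constant. For $\alpha<\gamma$ in $S'$ we have $p_\alpha,p_\gamma\in G$ and $e_j(\alpha,\gamma)\equiv g_j(\alpha)\equiv\sigma(j)$ for all $j$. So $S'$ is a clique.
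\end{proof}

Let $\mathbf S_0$ and $\mathbf S_1$ be balanced, with posets $P_0$ and $P_1$. Suppose a condition of $P_0\times P_1$ forces that $\dot Z$ is stationary, that the preassigned colours on $\dot Z$ are constantly $\sigma=\sigma_0{}^\frown\sigma_1$, and that $\dot Z$ omits $\sigma$. We work below this condition. By pressing down we may assume that no pair from $\dot Z$ has colour $\sigma$.

The set $S$ of $\alpha$ such that some $(p^0_\alpha,p^1_\alpha)$ forces $\alpha\in\dot Z$ is stationary. Apply the claim to $\mathbf S_0$, $\sigma_0$ and the conditions $p^0_\alpha$. Then apply it to $\mathbf S_1$, $\sigma_1$ and the conditions $p^1_\alpha$ on the resulting stationary set. For any $\alpha<\gamma$ in the final set, some condition forces that $\alpha,\gamma\in\dot Z$ and that this pair has colour $\sigma$. This is a contradiction.
\end{proof}

\begin{lemma}\label{linked}
$(\PFA^+)$ For every balanced system $\mathbf S$ there is a club $C$ such that $\mathbb B(\mathbf S,C)$ is $\sigma$--linked.
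\end{lemma}

\begin{proof}
Every finite power $\mathbf S^n$ is definable from $\mathbf S$, and is balanced by Lemma \ref{product}. By Lemma \ref{side}, $R_{\mathbf S}$ forces that each $\mathbb B(\mathbf S^n,D)\cong\mathbb B(\mathbf S,D)^n$ is c.c.c. So the finite support product of $\omega$ copies of $\mathbb B(\mathbf S,D)$ is c.c.c.\ as well, and it makes $\mathbb B(\mathbf S,D)$ a countable union of filters. The conclusion is a $\Sigma_1$ statement about $\mathbb B(\mathbf S,\omega_1)$, and we have forced it by a proper poset. Apply (A).
\end{proof}

\subsection{The iteration}

Call a finite support c.c.c.\ iteration \emph{small} if each iterand is forced to be a preorder on $\omega_1$ with largest element $0$. Its length is arbitrary. We take its conditions to be all finite partial functions from its length into $\omega_1$. Any iterand of size at most $\aleph_1$ can be put in this form. For $Q(e,E,D)$ we do so by fixing an enumeration of the finite partial functions from $\omega_1$ to $\omega$, and treating those outside $Q(e,E,D)$ as equivalent to the largest condition.

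Let $P$ be a small iteration. For each coordinate $\beta$ fix maximal antichains of $P\restr\beta$ deciding the $\aleph_1$ many instances of the order on the $\beta$-th iterand. A set $U$ of coordinates is \emph{closed} if, for each $\beta\in U$, it contains the domains of all conditions in these antichains. Every set of at most $\aleph_1$ coordinates is contained in a closed set of size at most $\aleph_1$. Let $P_U=\{p\in P:\dom(p)\sub U\}$. The next lemma is familiar from Shelah's iterations with restricted memory.

\begin{lemma}\label{memory}
Let $U$ be closed.
\begin{itemize}
\item[(a)] If $\dom(p)\cap\dom(p')\sub U$ and $w\in P_U$ extends $p\restr U$ and $p'\restr U$, then $w$, $p$ and $p'$ have a common extension.
\item[(b)] $P_U$ is a complete suborder of $P$. If a statement is decided by a maximal antichain contained in $P_U$ and $p$ forces it, then so does $p\restr U$.
\end{itemize}
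\end{lemma}

\begin{proof}
For (a), take the union of $w$ with the parts of $p$ and $p'$ outside $U$.

For (b), it suffices to show that $p\leq w\in P_U$ implies $p\restr U\leq w$. Indeed, this shows that members of $P_U$ compatible in $P$ are compatible in $P_U$. By (a), every member of $P_U$ compatible with $p\restr U$ is then compatible with $p$, and both assertions follow. We prove the implication by induction on the length of the iteration. If $\beta\in\dom(w)$, then $p\restr\beta$ forces $p(\beta)\leq w(\beta)$. Since $U$ is closed, (b) for $P\restr\beta$ shows that $p\restr(U\cap\beta)$ forces the same.
\end{proof}

In the next two lemmas, $M\sub M'$ are transitive models of $\ZFC$ with the same $\omega_1$, and $P\in M$ is a small iteration in $M$.

\begin{lemma}\label{stays}
If $M\models\MA_{\aleph_1}$, then $P$ is a small iteration in $M'$.
\end{lemma}

\begin{proof}
Maximal antichains stay maximal, so only the c.c.c.\ is in question. In $M'$, consider uncountably many conditions whose domains form a $\Delta$--system. The root is finite, so it is contained in a closed $U\in M$ of size at most $\aleph_1$ in $M$. By $\MA_{\aleph_1}$, $P_U$ is $\sigma$--centred in $M$. Hence two of our conditions have compatible restrictions to $U$. They are compatible by Lemma \ref{memory}(a).
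\end{proof}

\begin{lemma}\label{step}
Suppose $M\models\MM^+$, and $D\in M'$ is a club such that $D\setminus C$ is bounded in $\omega_1$ for every club $C\in M$. Suppose also that $|P|\leq\lambda=\lambda^{\aleph_1}$ in $M$. Then in $M'$ one can extend $P$ by at most $\lambda$ coordinates to a small iteration $P^+$ forcing the following: for every coherent colouring in $M[\dot G_P]$, the club $D$ is a countable union of homogeneous sets.
\end{lemma}

\begin{proof}
In $M$, let $(\dot e_x)_{x<\lambda}$ list the nice $P$--names for coherent colourings. By (D) and Lemma \ref{saturated} there are nice names $(\dot E_x)_{x<\lambda}$ in $M$ such that $P$ forces, over $M$, that every finite subfamily of $(\dot e_x,\dot E_x)_{x<\lambda}$ is balanced. In $M'$ let
$$P^+=P*\prod_{x<\lambda}Q(\dot e_x,\dot E_x,D),$$
where the product has finite support. We only need to show that $P^+$ is c.c.c.\ in $M'$.

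Consider uncountably many conditions $(p,q)$. We may assume that each $q$ is an actual finite function, and that $p$ forces $q(x)\in Q(\dot e_x,\dot E_x,D)$ for all $x\in\dom(q)$. We may also assume that the sets $\dom(p)$ form a $\Delta$--system with root $u$, and that the sets $\dom(q)$ form a $\Delta$--system with root $\{x_j:j<l\}$.

In $M$, take a closed $U\supseteq u$ of size at most $\aleph_1$ such that the values of all $\dot e_{x_j}$ and $\dot E_{x_j}$ are decided by maximal antichains contained in $P_U$. Up to isomorphism,
$$\mathbf S=(P_U,(\dot e_{x_j},\dot E_{x_j})_{j<l})$$
is a system in $M$. It is balanced there, because a stationary set in the extension by $P_U$ stays stationary in the extension by $P$. By Lemma \ref{linked} there is a club $C\in M$ such that $\mathbb B(\mathbf S,C)$ is $\sigma$--linked.

Fix $\eta<\omega_1$ with $D\setminus\eta\sub C$. We may assume that $q(x_j)\restr\eta$ is the same for all our conditions, for each $j$. By Lemma \ref{memory}(b), each condition $(p,q)$ gives rise to a member
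$$\bigl(p\restr U,\ (q(x_j)\restr[\eta,\omega_1))_{j<l}\bigr)$$
of $\mathbb B(\mathbf S,C)$. So two of our conditions, $(p,q)$ and $(p',q')$, give rise to compatible members. Let $w\in P_U$ be the first coordinate of a common extension. By Lemma \ref{memory}(a) there is $p^*$ extending $w$, $p$ and $p'$.

Any two points in the domain of $q(x_j)\cup q'(x_j)$ are both at least $\eta$, or both in $\dom(q(x_j))$, or both in $\dom(q'(x_j))$. Hence $p^*$ forces $q(x_j)\cup q'(x_j)\in Q(\dot e_{x_j},\dot E_{x_j},D)$ for all $j$. The other coordinates of $q$ and $q'$ are disjoint, so $(p,q)$ and $(p',q')$ are compatible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
Let $(\mathbb S_\alpha)_{\alpha\leq\kappa}$ be the revised countable support iteration whose $\alpha$-th iterand is the poset from (C) for the least supercompact cardinal above $|\mathbb S_\alpha|$. By the standard theory of such iterations \cite{Shelah}, $\mathbb S_\kappa$ is semiproper, has size $\kappa$ and the $\kappa$--c.c., and forces $\kappa=\aleph_2$. Let $H$ be generic, and for $\alpha<\kappa$ let $M_\alpha=V[H\restr(\alpha+1)]$. Then:

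\begin{itemize}
\item[($\circ$)] each $M_\alpha$ satisfies $\MM^+$, and $\lambda^{\aleph_1}=\lambda$ holds in $M_\alpha$ and in $V[H]$;
\item[($\circ$)] the clubs of $M_\alpha$ form a set of size $\aleph_1$ in $M_{\alpha+1}$, so their diagonal intersection $D_\alpha\in M_{\alpha+1}$ is contained in each of them modulo a bounded set;
\item[($\circ$)] every $\omega_1$--sequence of members of $V$ in $V[H]$ belongs to some $M_\alpha$.
\end{itemize}

We define small iterations $P_\alpha\in M_\alpha$ of size at most $\lambda$, each an initial segment of the later ones. Let $P_0$ be trivial. Given $P_\alpha$, first extend it in $M_\alpha$, by the usual iteration of length $\lambda$, to a small iteration $P'_\alpha$ forcing $\MA_{\aleph_1}$ and $2^{\aleph_0}=\lambda$ over $M_\alpha$. Then let $P_{\alpha+1}=(P'_\alpha)^+$ be given by Lemma \ref{step} for $M_\alpha\sub M_{\alpha+1}$ and $D_\alpha$. We make all choices through names fixed in $V$, so that $(P_\beta)_{\beta<\alpha}\in V[H\restr\alpha]$ for limit $\alpha\leq\kappa$. For such $\alpha$ let $P_\alpha=\bigcup_{\beta<\alpha}P_\beta$. By Lemma \ref{stays}, each $P_\beta$ remains c.c.c.\ in all later models. So the finite support limit $P_\alpha$ is c.c.c.\ in $M_\alpha$, or in $V[H]$ if $\alpha=\kappa$.

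Thus $\mathbb S_\kappa*\dot P_\kappa$ is semiproper and has the $\kappa$--c.c. Let $G$ be $P_\kappa$--generic over $V[H]$. Already $P'_0$ adds $\lambda$ reals, and counting nice names gives $2^{\aleph_0}=\lambda$ in $V[H][G]$. By the c.c.c.\ and the third item above, every subset of $\omega_1$ in $V[H][G]$ lies in $M_\alpha[G\cap P_\alpha]$ for some $\alpha<\kappa$.

If a coherent colouring lies in $M_\alpha[G\cap P_\alpha]$, then $P_{\alpha+1}$ partitions $D_\alpha$ into countably many sets homogeneous for it. So $\Hom$ holds in $V[H][G]$. Finally, suppose a poset on $\omega_1$ is c.c.c.\ in $V[H][G]$ and lies in $M_\alpha[G\cap P_\alpha]$, together with $\aleph_1$ given dense sets. It is then c.c.c.\ in $M_\alpha[G\cap P'_\alpha]$, where some filter meets those dense sets. So $\MA_{\aleph_1}$ holds in $V[H][G]$.
\end{proof}

\section{Final remarks}\label{last}

The following shows that $\Hom$ cannot be forced over $L$ by a cardinal--preserving poset, and that Theorem \ref{main}(4) requires at least an inaccessible cardinal.

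\begin{proposition}
$\Hom$ implies that there are no Kurepa trees.
\end{proposition}

\begin{proof}
Let $T\sub{}^{<\omega_1}2$ be a tree with countable levels $T_\alpha=\{t^\alpha_n:n<\omega\}$. Let $C$ be a club, and write $\alpha^C$ for $\min(C\setminus(\alpha+1))$. We first find a club $C'\sub C$ and a function $\pi$ on $T$ such that every cofinal branch $b$ satisfies $\pi(b\restr\alpha)=b\restr\alpha^C$ for all but countably many $\alpha\in C'$.

For $\gamma\in C$ and $s\in T_\gamma$, define a partial function $f_s$ on $(C\cap\gamma)\times\omega$ by $f_s(\alpha,n)=m$, where $n$ and $m$ are least with $t^\alpha_n=s\restr\alpha$ and $t^{\alpha^C}_m=s\restr\alpha^C$. Two such functions disagree at one point at most. By recursion on $\gamma\in C$ choose $c_\gamma:(C\cap\gamma)\times\omega\to\omega$ that extends, modulo a finite set, each $f_s$ with $s\in T_\gamma$ and each $c_\delta\restr((C\cap\delta)\times\{n\})$ with $\delta\in C\cap\gamma$ and $n<\omega$. This is possible because these are countably many partial functions, any two of which disagree only finitely often.

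Let $e_{n,m}(\alpha,\gamma)=1$ if and only if $\alpha\in C$ and $c_{\min(C\setminus\gamma)}(\alpha,n)=m$. These colourings are coherent. By $\Hom$, some club $C'\sub C$ has a countable partition into homogeneous sets for each of them. Let $E_{n,m}(\alpha)$ be the colour of the piece containing $\alpha$.

Let $b$ be a cofinal branch, let $f_b=\bigcup_{\gamma\in C}f_{b\restr\gamma}$, and let $Z=\{\alpha\in C':f_b(\alpha,n)=m\}$. For each $\gamma\in C$ we have $c_\gamma(\alpha,n)=m$ for all but finitely many $\alpha\in Z\cap\gamma$. So an uncountable subset of $Z$ that is homogeneous for $e_{n,m'}$ has colour $1$ exactly when $m'=m$. Hence, for all but countably many $\alpha\in Z$, $m$ is the only $m'$ with $E_{n,m'}(\alpha)=1$. This rule for computing $m$ from $\alpha$ and $n$ does not depend on $b$, and it gives $\pi$.

Now let $C^0=\omega_1$, $C^{i+1}=(C^i)'$ and $C^\omega=\bigcap_iC^i$. Note that $\alpha^{C^\omega}=\sup_i\alpha^{C^i}$. For a cofinal branch $b$, take $\alpha\in C^\omega$ above the exceptional points for all $i$. Then $b$ can be recovered from $b\restr\alpha$ by recursion along $C^\omega$. So $T$ has at most $\aleph_1$ cofinal branches.
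\end{proof}

We do not know the exact consistency strength of $\Hom+2^{\aleph_0}>\aleph_2$. Our model of $\Code$ contains a Luzin set, and we do not know whether $\Code+\MA_{\aleph_1}$ is consistent with $2^{\aleph_0}>\aleph_2$. Nor do our results settle the question from \cite{AG} of whether $\PFA$ for posets with the $\aleph_2$--chain condition is consistent with $2^{\aleph_0}>\aleph_2$, since the posets used for Theorem \ref{main}(1) need not have that chain condition.

\end{document}
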